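\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{Optimal approximate kink-kink solutions for the $\phi^6$ model\\ in the low-speed limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k$, Moutinho constructed an approximate solution of the $\phi^6$ model which describes an elastic collision of two kinks of low speed $v$, with an error of order $v^{2k}$ up to logarithms. We determine how small this error can be. We construct one approximate solution which is exact outside a time interval of length two and has error at most $\exp(-\frac{\pi}{2v}-\frac{c}{v\ln^2v})$. We prove that no approximate solution has error below $\exp(-\frac{\pi}{2v}-\frac{C}{v\ln^2v})$. The same bounds hold for the infimum over time of the $L^2$ norm of the time derivative of the exact two-kink solution.
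\end{abstract}

\section{Introduction}
The $\phi^6$ model is the wave equation with potential $U(\phi)=\phi^2(1-\phi^2)^2$,
\begin{equation}\label{eq}
\Lambda(\phi):=\partial_t^2\phi-\partial_x^2\phi+U'(\phi)=0,\qquad (t,x)\in\R\times\R.
\end{equation}
Its solutions of finite energy are global, and they conserve the energy and the momentum
\[
\int_\R\tfrac12(\partial_t\phi)^2+\tfrac12(\partial_x\phi)^2+U(\phi)\,dx,\qquad -\int_\R\partial_t\phi\,\partial_x\phi\,dx.
\]
The vacua $-1,0,1$ are joined by the kinks
\[
H_{0,1}(x)=\frac{e^{\sqrt2x}}{\sqrt{1+e^{2\sqrt2x}}},\qquad H_{-1,0}(x)=-H_{0,1}(-x).
\]
For $0<v<1$ and $\gamma=(1-v^2)^{-1/2}$, an outgoing pair of kinks and an incoming pair with shift $\mathsf e\in\R$ are given by
\begin{align*}
\mathcal K^+(t,x)&=H_{0,1}(\gamma(x-vt))+H_{-1,0}(\gamma(x+vt)),\\
\mathcal K^-(t,x)&=H_{0,1}(\gamma(x+vt-\mathsf e))+H_{-1,0}(\gamma(x-vt+\mathsf e)).
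\end{align*}

Chen and Jendrej \cite{CJ} proved that exactly one solution of \eqref{eq} converges exponentially to $\mathcal K^+$ in the energy norm as $t\to+\infty$. Pairs of kinks with nearly minimal energy were studied in \cite{M0}, kink clusters in \cite{JL}, and the asymptotic stability of one kink in \cite{KMMV}. Simulations indicate that slow kinks bounce almost elastically \cite{GKL}.

The closest earlier results are due to Moutinho. For each $k\ge2$ and $v<\delta(k)$, he constructed in \cite{M1} a function $\phi_k$ which converges to $\mathcal K^\pm$ as $t\to\pm\infty$ and satisfies
\begin{equation}\label{old}
\norm{\partial_t^l\Lambda(\phi_k)(t)}_{H^s}\le C(k,s,l)\,v^{2k+l}\big(v|t|+\ln v^{-2}\big)^{n_k}e^{-2\sqrt2v|t|}.
\end{equation}
He deduced in \cite{M2} that the defect of the true collision is smaller than every power of $v$. These papers give neither an exponential bound nor a lower bound. For nearly equal solitons of the quartic gKdV equation, by contrast, Martel and Merle \cite{MM} found a defect of polynomial size.

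Exponentially small effects are classically studied near a complex singularity of the leading approximation. This was done for small breathers by Segur and Kruskal \cite{SK} and, rigorously, by Gomide, Guardia, Seara and Zeng \cite{GGSZ}. We borrow this strategy. It gives a lower bound only if a Stokes constant is nonzero, which is usually hard to decide for a given equation. Here we prove the required nonvanishing, using that the masses at the vacua $0$ and $1$ are different.

\subsection{Main Results}
We write $\vec f=(f,\partial_tf)$.
\begin{definition}
A real function $\psi$ is an \emph{elastic profile} with speed $v$ and shift $\mathsf e$ if $\vec\psi-\vec{\mathcal K}^+\in C(\R;H^1\times L^2)$, $\Lambda(\psi)\in L^\infty_{loc}(\R;L^2)$, and
\[
\lim_{t\to\pm\infty}|t|^N\norm{\vec\psi(t)-\vec{\mathcal K}^\pm(t)}_{H^1\times L^2}=0\quad\text{for every }N.
\]
\end{definition}

\begin{theorem}\label{upper}
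There are $c,v_0>0$ such that for $0<v<v_0$ there is a smooth elastic profile $\phi_v$, odd in $x$, with speed $v$ and shift
\[
\mathsf e_v=\frac1{\sqrt2}\ln\frac2{v^2}+O(v^{7/4}),
\]
which solves \eqref{eq} exactly for $|t-\frac{\mathsf e_v}{2v}|\ge1$ and satisfies, for all $s\ge0$ and all integers $l\ge0$,
\[
\sup_{t\in\R}\norm{\partial_t^l\Lambda(\phi_v)(t)}_{H^s}\le C(s,l)\exp\Big(-\frac\pi{2v}-\frac c{v\ln^2v}\Big).
\]
The convergence to $\mathcal K^\pm$ is exponential in every Sobolev norm.
\end{theorem}

Thus a single function satisfies \eqref{old} for all $k$. The next theorem shows that the constant $\pi/2$ and the order of the second term are both optimal. It makes no symmetry assumption.

\begin{theorem}\label{lower}
There are $C,v_0>0$ such that every elastic profile $\psi$ with speed $v<v_0$ and shift $\mathsf e$, where $|\mathsf e-\frac1{\sqrt2}\ln\frac2{v^2}|\le1$, satisfies
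\[
\sup_{t\in\R}e^{v|t|}\norm{\Lambda(\psi)(t)}_{L^2}\ge\exp\Big(-\frac\pi{2v}-\frac C{v\ln^2v}\Big).
\]
\end{theorem}

A solution which stops at some instant is symmetric in time, so its collision is elastic. We also measure how close the exact solution comes to stopping.

\begin{theorem}\label{kinetic}
For small $v$, the solution $\phi^+$ of \eqref{eq} which converges exponentially to $\mathcal K^+$ satisfies
\[
\exp\Big(-\frac\pi{2v}-\frac C{v\ln^2v}\Big)\le\inf_{t\in\R}\norm{\partial_t\phi^+(t)}_{L^2}\le\exp\Big(-\frac\pi{2v}-\frac c{v\ln^2v}\Big).
\]
\end{theorem}

\begin{remark}
We do not determine the best constants $c$ and $C$. In the arXiv version of \cite{M1} the shift is stated with $\ln(8/v^2)$. The distance used there, $\frac1{\sqrt2}\ln(8v^{-2}\cosh^2(\sqrt2vt))$, equals $2v|t|+\frac1{\sqrt2}\ln(2/v^2)+o(1)$ as $|t|\to\infty$, which agrees with our value.
\end{remark}

\subsection{Organization of the manuscript}
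Section \ref{S2} constructs an exact solution for complex times, up to a bounded distance from the singularities of the kink trajectory. Section \ref{S3} studies its imaginary part along imaginary times, where the equation is elliptic, and proves a stability estimate for real times. Section \ref{S4} proves Theorem \ref{upper}.

Section \ref{S5} proves the lower bounds by contradiction. If they fail, a limit near the singularity gives a solution of a linear elliptic equation which contains none of the modes trapped between the kinks. A monotonicity formula shows that this solution decays abnormally fast, and an explicit computation of its far field excludes such decay. The Appendix contains the proof of a spectral lemma.

\subsection{Notation}
From now on we use the variables $(\sqrt2t,\sqrt2x)$ and call them $(t,x)$ again. Speeds are unchanged. Up to a factor $2$, the operator becomes $\Lambda(\phi)=\phi_{tt}-\phi_{xx}+W'(\phi)$ with $W=U/2$. The kink becomes $H(y)=e^y(1+e^{2y})^{-1/2}$, and
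\[
H'=H(1-H^2),\quad H''=H'(1-3H^2),\quad \int_\R H'^2=\tfrac14,\quad V_0:=W''(H)=1-12H^2+15H^4\ge-\tfrac75.
\]
As in \cite{KMMV}, we use the factorization by $\mathsf D=\partial_y-H''/H'$:
\begin{equation}\label{darboux}
L:=-\partial_y^2+V_0=\mathsf D^*\mathsf D,\qquad \mathsf D\mathsf D^*=-\partial_y^2+1+3H^4.
\end{equation}
Thus $LH'=0$, and $L\ge1$ on the orthogonal complement of $H'$. We set
\[
S=\frac\pi{2v},\qquad a(t)=\ln\frac{\sqrt8\cosh vt}v,\qquad\text{so that}\quad\ddot a=8e^{-2a},\quad\dot a^2=v^2-8e^{-2a}.
\]
The constants $c,C>0$, and those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$, do not depend on $v$.

\section{Functional analysis methods}\label{S2}
\subsection{The complex domain and the first approximation}
We choose large constants $y_0,N_0,R$ in this order, and then take $v$ small. In this section implicit constants may depend on $y_0$, but not on $N_0$ or $R$. Let $T_*=10/v^2$ and
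\[
D=\{t\in\mathbb C:|\im t|<\min(\re t+S-R,\ 2(T_*-\re t))\},\qquad\rho=|e^{-a}|,\qquad\kappa=v+\rho.
\]
The set $D$ is a convex quadrilateral, with nonreal vertices $P$ and $\bar P$, where $\im P>0$. The function $a$ is holomorphic near $\bar D$. All objects below are symmetric under conjugation, so we estimate them for $\im t\ge0$.

\begin{lemma}\label{geometry}
For $t\in D$ with $\im t\ge0$,
\begin{gather*}
\kappa\simeq v+|t-iS|^{-1}\lesssim R^{-1},\qquad\rho\simeq\kappa e^{-v\re t},\qquad|\dot a|\lesssim\kappa,\\
|a|\lesssim\min(\kappa^{-1},\ln\rho^{-1}),\qquad-\tfrac1{10}\le\arg(a-y_0)\le\tfrac\pi4-N_0\kappa.
\end{gather*}
\end{lemma}
\begin{proof}
If $v\re t\le1$, then $|\cosh vt|\simeq v|t-iS|$, $\im a=O(1)$ and $\re a\ge\ln R-C$. If $v\re t\ge1$, then $a=vt+\ln(1/v)+O(1)$, so $\kappa\simeq v$ and $|a|\lesssim1/v$. In this case $\re(a-y_0)-\im a\ge\ln(1/v)-C$, which gives $\frac\pi4-\arg(a-y_0)\gtrsim v\ln(1/v)$. All the claims follow.
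\end{proof}

We consider odd functions of $x$, and replace the half-line by the contour
\[
C_t=[0,a-y_0]\cup(a-y_0+[0,\infty)).
\]
It is parametrized by $\xi(t,\sigma)=\sigma(a-y_0)$ for $0\le\sigma\le1$ and $\xi(t,\sigma)=a-y_0+\sigma-1$ for $\sigma\ge1$. Put
\[
y=x-a,\qquad h=\tfrac54(\re y-y_0)_+,\qquad\norm f_p=\norm{e^hf}_{L^p(C_t,|dx|)},\qquad\langle f,g\rangle=\int_{C_t}fg\,dx.
\]
A family of functions on $C_t$ is called holomorphic if it is holomorphic in $t$ at fixed $\sigma$. Its derivatives are defined by $f_x=f_\sigma/\xi_\sigma$ and $f_t=\partial_t|_\sigma f-\xi_tf_x$. Then $|\xi_t|\lesssim\kappa$ and $\frac d{dt}\langle f,g\rangle=\langle f_t,g\rangle+\langle f,g_t\rangle$.

Our first approximation is modelled on the two-kink solution of the sine-Gordon equation \cite{PS}:
\[
\Psi=\frac z{\sqrt{1+z^2}},\qquad z=2e^{-ka}\sinh kx,\qquad k=(1-v^2+4e^{-2a})^{-1/2}.
\]
Both $\Psi$ and $\mathcal R:=\Lambda(\Psi)$ depend on $t$ only through $a$. Let
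\[
Z=-\Psi_a,\qquad m=\langle Z,Z\rangle,\qquad\mathcal P=\partial_t^2-\partial_x^2+W''(\Psi).
\]

\begin{lemma}\label{ansatz}
For $t\in D$ and $1\le p\le\infty$, with $H=H(y)$,
\begin{gather}
|\Psi-H|\lesssim\kappa^2e^{-h}\max(1,e^{-\re y}),\qquad|\Psi^2-H^2|\lesssim\kappa^2e^{-h},\label{an1}\\
\norm{\Psi-H}_p+\norm{Z-H'}_p+\norm{Z_a+H''}_p\lesssim\kappa,\qquad\norm{Z_{aa}}_p\lesssim1,\label{an2}\\
\norm{\mathcal R-8(1-k)ae^{-2a}(2H'+H'')}_p\lesssim\kappa^2\rho^2,\qquad\norm{\mathcal R}_p+\norm{\mathcal R_a}_p\lesssim\kappa^2\rho^2|a|,\label{an3}\\
|m-\tfrac14|+|\langle Z_a,Z\rangle|+|\langle W'''(\Psi)Z^2,Z\rangle|\lesssim\kappa.\label{an4}
\end{gather}
The pointwise bounds persist within a fixed distance of $C_t$. For any holomorphic $b(t)$,
\begin{equation}\label{PbZ}
\mathcal P(bZ)=(\ddot b+16e^{-2a}b)Z+(2\dot a\dot b-16e^{-2a}b)Z_a-b\mathcal R_a.
\end{equation}
\end{lemma}
\begin{proof}
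We have $z=e^{ky}-e^{-2ka-ky}$, $|k-1|\lesssim\kappa^2$ and $|(k-1)a|\lesssim\kappa$. On the first piece of $C_t$, $z$ is small, $|y|\lesssim|\re y|$, and $|e^{-2ka-ky}|\lesssim\rho^2e^{-\re y}=\rho e^{-\re x}$. On the second piece $y$ is real, and $\Psi=(1+z^{-2})^{-1/2}$ for large $y$. Taylor expansion gives \eqref{an1} and \eqref{an2}. Then \eqref{an4} follows from Cauchy's theorem, since $\int_\R H'H''=0$ and $\int_\R W'''(H)H'^3=-\int_\R H'LH''=0$.

Write $\Psi=H(\theta)$ with $\theta=\ln z$. We have
\[
-\theta_{xx}=\theta_x^2-k^2=4k^2e^{-2ka-2\theta},\qquad e^{-2\theta}(H'-H'')(\theta)=(2H'+H'')(\theta),
\]
and $k^2(1-\dot a^2-4e^{-2a})=1$. Therefore
\[
\mathcal R=4k^2(e^{-2ka}-e^{-2a})(2H'+H'')(\theta)+\big(\dot a^2\theta_{aa}+\ddot a(\theta_a+k^2)\big)H'(\theta)+\dot a^2(\theta_a^2-k^2)H''(\theta).
\]
The function $\theta_a+k=k_a(x\coth kx-a)$ and its derivatives in $a$ are $O(\rho^2(1+|y|))$. This gives \eqref{an3}. Finally, differentiate $\mathcal R=\dot a^2\Psi_{aa}+\ddot a\Psi_a-\Psi_{xx}+W'(\Psi)$ with respect to $a$. The result is \eqref{PbZ} for $b=1$, and the general case follows from $Z_t=\dot aZ_a$.
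\end{proof}

\subsection{Inversion of the linearized operator}
The operator $\mathcal P$ is elliptic along time contours which are nowhere horizontal.

\begin{lemma}\label{linear}
There is a linear map $f\mapsto u$, commuting with conjugation, with the following property. If $f$ is holomorphic on $D$ and $\norm f_2\le\kappa^{9/4}\rho$, then $u$ is holomorphic with values in $H_0^1$, $\norm u_2+\norm u_{10}\lesssim\kappa^{5/4}\rho$, and, weakly,
\begin{equation}\label{mu}
\mathcal Pu=f-\mu Z,\qquad m\mu=\langle f,Z\rangle-\langle u,\mathcal PZ\rangle+2\tfrac d{dt}\langle u,Z_t\rangle.
\end{equation}
If $|\im t|\le3S$ and $\dist(t,\partial D)\ge1$, then also $\norm{u_x}_2\lesssim\kappa^{5/4}\rho$.
\end{lemma}
\begin{proof}
With $\mu$ defined by \eqref{mu}, we solve
\begin{equation}\label{pen}
\mathcal Pu+\mu Z+m^{-1}\langle u,Z\rangle Z=f,\qquad u(P)=u(\bar P)=0.
\end{equation}
Pairing with $Z$ shows that $n=\langle u,Z\rangle$ satisfies $\ddot n+n=0$. Since $n(P)=n(\bar P)=0$ and $\sin(P-\bar P)\ne0$, we get $n=0$, and hence \eqref{mu}.

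\textbf{Step 1.} (Coercivity.) The contours $\Gamma=[\bar P,r]\cup[r,P]$, $r\in D\cap\R$, foliate $D$. Parametrize one of them by arclength, with $dt=i\zeta\,ds$. On its upper half, $-\frac\pi4\le\arg\zeta\le\arctan\frac12$.

Let $\varpi(s)$ be real with $|\varpi'|\lesssim\kappa$, and put $\tilde u=e^{\varpi+h}u$. Multiply \eqref{pen} by $e^{2\varpi+2h}\bar u$ and integrate against $\zeta\,dx\,ds$. Write $dx=j\,|dx|$. Up to errors $O(\kappa)\int(|\tilde u_s|^2+|\tilde u_x|^2+|\tilde u|^2)|dx|$, the terms quadratic in $u$ have the density
\[
\int_{C_t}\Big(\frac j\zeta|\tilde u_s|^2+\frac\zeta j|\tilde u_x|^2+j\zeta V_0|\tilde u|^2\Big)|dx|+\zeta\int_{y>y_0}\Big(\tfrac{5i}2\im(\tilde u_x\bar{\tilde u})-\tfrac{25}{16}|\tilde u|^2\Big)dy+4\zeta\langle\tilde u,e^{-h}H'\rangle\langle\bar{\tilde u},e^hH'\rangle.
\]
Here $\tilde u_s$ is taken at fixed $\sigma$. The last term equals $4\zeta|\int_{-y_0}^{y_0}\tilde uH'|^2$, up to an absolute constant times $e^{-y_0}\int|\tilde u|^2$. We take real parts in three regions.

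On the first piece of $C_t$, Lemma \ref{geometry} gives $\re(j/\zeta)\ge N_0\kappa/2$ and $\re(j\zeta V_0)\ge\frac14$.

On $|y|\le y_0$ we have $j=1$. By \eqref{darboux}, $L+4\langle\cdot,H'\rangle H'\ge1$ on the line. Localizing with a partition of unity at scale $y_0$ shows that
\[
\int_{-y_0}^{y_0}\big(|\tilde u_y|^2+V_0|\tilde u|^2\big)+4\Big|\int_{-y_0}^{y_0}\tilde uH'\Big|^2\ge c\norm{\tilde u}_{H^1(-y_0,y_0)}^2,
\]
with $c$ independent of large $y_0$.

On $y>y_0$ we use $|\im\zeta|\le\re\zeta$, the fact that $V_0$ is close to $4$, and the positivity of the form $X^2-\frac52XY+(4-\frac{25}{16})Y^2$.

For $y_0$, then $N_0$, then $R$ large, all errors are absorbed. The problem on $\Gamma$ is therefore coercive, and
\[
\int_\Gamma e^{2\varpi}\big(\norm u_2^2+\kappa\norm{u_s}_2^2+\kappa\norm{u_x}_2^2\big)ds\lesssim\int_\Gamma e^{2\varpi}\norm f_2^2\,ds.
\]
Choose $\varpi(s)=-C_1|\int_{s_1}^s\kappa|$ with a large fixed $C_1$. The logarithmic derivatives of $\kappa$ and $\rho$ are $O(\kappa)$, so the right side is $O(\kappa^{7/2}\rho^2)$, evaluated at $s_1$. Hence the $H^1$ norm of $e^hu$ over a unit arc containing $s_1$ is $O(\kappa^{5/4}\rho)$. The trace inequality gives the bounds in $L^2$ and $L^{10}$.

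\textbf{Step 2.} (Holomorphy.) Take independent real functions $e_j(\sigma)\in C_c^\infty(0,\infty)$ with dense span in $H^1_0$. Look for $u^N=e^{-h}\sum_{j\le N}c_j(t)e_j$ satisfying \eqref{pen} when tested against $e^he_i$, $i\le N$. This is a linear second order system for $(c_j)$ with bounded holomorphic coefficients. Its leading matrix $(\int e_ie_j\xi_\sigma\,d\sigma)$ is invertible on $\bar D$, because $\re\xi_\sigma>0$. So its solutions are holomorphic in $D$ and continuous on $\bar D$.

Step 1 applies to this system. It gives uniqueness, hence existence, for the two-point problem, with bounds independent of $N$ on every $\Gamma$. On each $\Gamma$, $u^N$ converges weakly to the solution given by the Lax--Milgram theorem. The mean value inequality bounds $u^N$ locally uniformly in $H_0^1$, so the limit is holomorphic. The same inequality gives the last claim, since the foliation has bounded distortion for $|\im t|\le4S$.
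\end{proof}

\begin{lemma}\label{ode}
Let $\mu_0,\mu_1$ be holomorphic on $D$, with $|\mu_0|\le\kappa^{11/4}\rho$ and $|\mu_1|\le\kappa^{7/4}\rho$. Then $\ddot b+16e^{-2a}b=\mu_0+\dot\mu_1$ has a solution with $|b|\lesssim\kappa^{3/4}\rho$ and $|\dot b|\lesssim\kappa^{7/4}\rho$. The solution map is linear and commutes with conjugation.
\end{lemma}
\begin{proof}
For any constant $t_1$, the functions $b_1=\dot a$ and $b_2=v^{-2}((t-t_1)\dot a-1)$ solve the homogeneous equation and have Wronskian $1$. The kernel $G(t,s)=b_1(s)b_2(t)-b_1(t)b_2(s)$ does not depend on $t_1$. Set
\[
b(t)=\int_{T_*}^t\big(G(t,s)\mu_0(s)-\partial_sG(t,s)\mu_1(s)\big)ds.
\]
On the segment $s\in[t,T_*]$ we have $\re(s-t)\ge|s-t|/3$ and $|s-iS|\gtrsim|t-iS|+|s-t|$. Take $t_1=iS$ if $|t-iS|\le1/v$, so that $b_2$ has a double zero at $iS$, and take $t_1=t$ otherwise. This gives
\[
|\partial_t^i\partial_s^jG|\lesssim\kappa(t)^{1+i}\kappa(s)^{j-2}(1+v|s-t|),\qquad i,j\in\{0,1\}.
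\]
By Lemma \ref{geometry}, $\int_{[t,T_*]}\kappa(s)^{3/4}\rho(s)(1+v|s-t|)\,|ds|\lesssim\kappa(t)^{-1/4}\rho(t)$, and both bounds follow.
\end{proof}

\subsection{An exact solution for complex times}
Let $D'=\{t\in D:|\im t|<2S,\ \dist(t,\partial D)>2\}$.

\begin{proposition}\label{complex}
There is $r_0>0$, independent of $v$, and a solution $\phi$ of $\Lambda(\phi)=0$ which is holomorphic in both variables on $\{t\in D',\ \dist(x,C_t)<r_0\}$. It is real for real $(t,x)$, odd near $x=0$, and satisfies $|\phi-\Psi|\lesssim\kappa^{3/4}\rho e^{-h}$. On $C_t$,
\begin{equation}\label{decomp}
\phi=\Psi+b(t)Z+u,\qquad|b|\le\kappa^{3/4}\rho,\qquad|u|\lesssim\kappa^{5/4}\rho e^{-h}.
\end{equation}
Wherever $\dist(t,\partial D)\gtrsim\kappa^{-1}$,
\begin{equation}\label{beq}
\ddot b+16e^{-2a}b=-16(1-k)ae^{-2a}+O(\kappa^4).
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1.} (Fixed point.) Consider the holomorphic pairs $(b,u)$, symmetric under conjugation, in the ball
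\[
|b|\le\kappa^{3/4}\rho,\qquad|\dot b|\le\kappa^{7/4}\rho,\qquad\norm u_2+\norm u_{10}\le\kappa^{5/4}\rho.
\]
Put $\varepsilon=bZ+u$ and
\[
f=-\mathcal R-\big(W'(\Psi+\varepsilon)-W'(\Psi)-W''(\Psi)\varepsilon\big)-(2\dot a\dot b-16e^{-2a}b)Z_a+b\mathcal R_a.
\]
Since $W'$ has degree five and $\rho|a|\lesssim\kappa^{7/8}$, Lemma \ref{ansatz} gives $\norm f_2\lesssim\kappa^{5/2}\rho$. By \eqref{an4},
\begin{equation}\label{proj}
|\langle f+\mathcal R,Z\rangle|\lesssim\kappa|b|^2+|b|^3+|b|(\norm u_2+\norm u_{10})+(\norm u_2+\norm u_{10})^2+\kappa^{15/4}\rho\lesssim\kappa^3\rho.
\end{equation}
Let $\hat u$ and $\mu$ be given by Lemma \ref{linear}. Write $\mu=\mu_0+\dot\mu_1$ with $\mu_1=2\langle\hat u,Z_t\rangle/m$. As $\norm{\mathcal PZ}_2\lesssim\kappa^2$, we have $|\mu_0|\lesssim\kappa^{23/8}\rho$ and $|\mu_1|\lesssim\kappa^{9/4}\rho$. Let $\hat b$ be given by Lemma \ref{ode}.

The map $(b,u)\mapsto(\hat b,\hat u)$ sends the ball into its dilate by a factor $CR^{-1/8}$. The same estimates for differences bound its Lipschitz constant by $CR^{-1/8}$. By \eqref{PbZ}, its fixed point gives a weak solution $\phi=\Psi+\varepsilon$. Formula \eqref{beq} follows from \eqref{an3}, \eqref{proj} and Cauchy's estimate for $\dot\mu_1$.

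\textbf{Step 2.} (Extension in $x$.) The last claim of Lemma \ref{linear} gives \eqref{decomp}. Cauchy's estimates in $t$ and the equation then bound $e^h\varepsilon$ by $C\kappa^{3/4}\rho$ in $H^2$ of each piece of $C_t$. At $\sigma=1$, the weak formulation makes $\xi_t\partial_t|_\sigma\varepsilon+(1-\xi_t^2)\varepsilon_x$ continuous, so $\varepsilon_x$ is continuous.

Thus $\varepsilon$ has holomorphic Cauchy data of size $O(\kappa^{3/4}\rho e^{-h})$ on each curve $x=\xi(t,\sigma)$. These curves are uniformly noncharacteristic. The Cauchy--Kovalevskaya theorem gives holomorphic solutions of the same size on balls of a fixed radius. Its uniqueness statement holds among solutions which are holomorphic in $t$ and only $C^1$ in the transversal variable \cite{Ni}. Hence these solutions coincide with $\varepsilon$ on the contours, and with each other after the radius is reduced. Uniqueness also gives oddness, since $\phi(t,0)=0$.
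\end{proof}

\section{Auxiliary estimates}\label{S3}
The constants $y_0,N_0,R$ are now fixed, and $\norm\cdot$ denotes the usual $L^2$ norm.

For large real $a$, let $L_a=-\partial_x^2+V_0(x-a)$ on $(0,\infty)$, with the Dirichlet condition. Its essential spectrum is $[4,\infty)$. Let $\omega_0(a)^2\le\omega_1(a)^2\le\dots\le4$ be its min-max values, with $\omega_n\ge0$. The next lemma is proved in the Appendix.

\begin{lemma}\label{spec}
The functions $\omega_n^2$ are nonincreasing and uniformly Lipschitz. As $a\to\infty$, $\omega_0\to0$ and the normalized ground state is $2H'(x-a)+o(1)$ in $L^2$. For $n\ge1$,
\[
1+ca^{-2}\le\omega_n\le1+C_na^{-2},\qquad\text{and}\qquad\omega_{n+1}-\omega_n\ge ca^{-10}\ \text{ if }\omega_{n+1}<2.
\]
\end{lemma}

Let $t_0$ be real with $|t_0|\le v^{2/3}$, and let $\tau_0$ be a large constant. For $\tau_0\le\tau\le S+2$ and $x\ge0$, set
\[
w(\tau,x)=\im\phi(t_0+i(S-\tau),x),\qquad\mathsf a(\tau)=a(i(S-\tau))=\ln\frac{\sqrt8\sin v\tau}v.
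\]
Here $\kappa\simeq1/\tau$ and $a(t_0+i(S-\tau))=\mathsf a+O(\tau^{-5/3})$, so $w$ is well defined. It is odd about $\tau=S$, with $w_\tau(S)=-\phi_t(t_0)$. It solves
\begin{equation}\label{weq}
w_{\tau\tau}+w_{xx}=Vw,\qquad w(\tau,0)=0,\qquad V=\tfrac12\int_{-1}^1W''(\re\phi+i\lambda w)\,d\lambda\in\R.
\end{equation}
By Proposition \ref{complex}, \eqref{an1} and Cauchy's estimates, for every multi-index $j$,
\begin{equation}\label{Vest}
|\partial^jw|+|\partial^j(V-V_0(x-\mathsf a))|\le C_j\tau^{-3/2}e^{-\frac54(x-\mathsf a)_+}.
\end{equation}
Put $\delta(\tau)=\tau^{-1/8}$. The following estimate is in the spirit of Agmon and Nirenberg \cite{AN}.

\begin{lemma}\label{gap}
Let $\tau_0\le\tau_1\le S/2$. Let $n\ge0$ satisfy $\omega_n(\mathsf a)+2\delta\le2$ on $[\tau_1,S]$, and put $\omega=\omega_{n+1}(\mathsf a)-\delta$. Let $\Pi_n$ be the projection on the first $n+1$ eigenfunctions of $L_{a(0)}$. Then for $\tau_1\le\tau\le S$,
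\[
\norm{w(\tau)}e^{\int_{\tau_1}^\tau\omega}\le e^{4\sqrt{\tau_1}}\sup_{[\tau_1,\tau_1+2\sqrt{\tau_1}]}\norm w+C\norm{\Pi_n\phi_t(t_0)}e^{\int_{\tau_1}^S\omega}.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{spec}, $\frac12\le\omega\le2$, $|\omega'|\lesssim1/\tau$, and $\omega$ is at distance at least $\delta$ from the spectrum of $\sqrt{L_{\mathsf a}}$. Let the left side be maximal at $\tau_2$. We may assume that $\tau_2>\tau_1+2\sqrt{\tau_1}$.

Put $\ell=\sqrt{\tau_2}$, and let $\Omega,\bar\omega,\bar\delta$ be the values of $\sqrt{L_{\mathsf a}},\omega,\delta$ at $\min(\tau_2+\ell,S)$. Let $f=\chi((\tau-\tau_2)/\ell)w$, where $\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$. Maximality, \eqref{Vest} and elliptic estimates for $w_\tau$ give, for $\tau\le S$,
\[
\norm{f''-\Omega^2f}\lesssim\ell^{-1}\norm{w(\tau_2)}e^{-\bar\omega(\tau-\tau_2)}.
\]
On the spectral subspace $\Omega\ge\bar\omega+\bar\delta$, we recover $f(\tau_2)$ with the Dirichlet Green function of $(-\infty,S]$. Its norm is $O(e^{-(\bar\omega+\bar\delta)|\tau-\tau_2|})$. On the subspace $\Omega\le\bar\omega-\bar\delta$, we solve the Cauchy problem from $\tau=S$, where $f=0$. Its kernel $\Omega^{-1}\sinh(\Omega(\tau-\tau_2))$ has norm $O(e^{(\bar\omega-\bar\delta)(\tau-\tau_2)})$. Therefore
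\[
\norm{w(\tau_2)}\le\frac C{\ell\bar\delta}\norm{w(\tau_2)}+C\,\mathbf 1_{\{S-\tau_2<\ell\}}\norm{\Pi_n\phi_t(t_0)}e^{\bar\omega(S-\tau_2)}.
\]
The first term is absorbed for large $\tau_0$. In the second, $\bar\omega(S-\tau_2)=\int_{\tau_2}^S\omega+O(1)$.
\end{proof}

We turn to real times $t\ge-1/v$, and extend $\phi$ oddly to $x\in\R$. Let $\tilde\phi=\Psi+\chi(t)(\phi-\Psi)$, where the cutoff $\chi$ equals $1$ for $t\le T_*-5$ and $0$ for $t\ge T_*-4$. With $a_0=\ln(\sqrt2/v)$, the function $\tilde\phi$ converges exponentially, in every Sobolev norm, to the pair of boosted kinks centered at $\pm(vt+a_0)$. Moreover,
\begin{equation}\label{tilde}
\norm{\Lambda(\tilde\phi)}_{H^j}\le C_j\rho\,\mathbf 1_{\{t\ge T_*-5\}}\le C_je^{-5/v}e^{-vt/2}.
\end{equation}
The next proof uses the usual localized energy-momentum functional; compare \cite{CJ,M2}.

\begin{lemma}\label{stab}
Let $0<\epsilon\le e^{-1/v}$ and $u=\psi-\tilde\phi$. Suppose that $\vec u$ is continuous in $H^1\times L^2$ and decays there faster than every power of $t$. If $\norm{\Lambda(\psi)-\Lambda(\tilde\phi)}\le\epsilon e^{-vt/2}$ for $t\ge-1/v$, then for these $t$,
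\[
\norm{\vec u(t)}_{H^1\times L^2}\le\epsilon\,e^{C/\sqrt v}e^{-vt/4}.
\]
\end{lemma}
\begin{proof}
In this proof $V=V_0(\gamma(|x|-a))$. We have $e^{-a}\simeq ve^{-vt}$ and $k-\gamma=O(e^{-2a})$. Hence, as long as $\norm u_{H^1}\le1$,
\[
u_{tt}-u_{xx}+Vu=f,\qquad\norm f\lesssim v^{7/4}e^{-vt}\norm u+\norm u_{H^1}^2+\epsilon e^{-vt/2}.
\]
Let $\beta=\dot a\chi(x/a)$, where $\chi$ is smooth and odd, $|\chi|\le1$, and $\chi=1$ on $[\frac14,\infty)$. Put $u_1=u_t+\beta u_x$ and $\eta=C_1v/(2+vt)$ with $C_1$ large, and define
\[
\mathcal F=\int_\R u_1^2+(1-\beta^2)u_x^2+Vu^2+\eta^2u^2\,dx.
\]
The operator $-(1-v^2)\partial_x^2+V$ maps the two functions $H'(\gamma(\pm x-a))$ to $O(e^{-2a})$ in $L^2$. By \eqref{darboux} and localization, it is uniformly coercive on their orthogonal complement. Since $|\beta|\le v$, it follows that
\[
\norm{u_1}^2+\eta^2\norm u_{H^1}^2\lesssim\mathcal F,\qquad\norm u_{H^1(|x|\le a/4)}^2\lesssim(1+e^{-3a/2}\eta^{-2})\mathcal F.
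\]
Integration by parts, justified by approximation, gives
\[
\dot{\mathcal F}=\int(V_t+\beta V_x)u^2+2\beta_tu_tu_x-\beta_x(u_t^2+u_x^2-Vu^2-\eta^2u^2)+2(f+\eta^2u)u_1+2\eta\dot\eta u^2.
\]
The functions $V_t+\beta V_x$, $\beta_x$ and $\beta_t-\ddot a\chi(x/a)$ are supported in $|x|\le a/4$ and are $O(v/a)=O(\eta)$. Also $\ddot a\lesssim v^2e^{-2vt}$. As long as $\norm u_{H^1}\le\eta^2$, we obtain
\[
|\dot{\mathcal F}|\lesssim(\eta+v^{1/2}e^{-vt/2})\mathcal F+\epsilon e^{-vt/2}\sqrt{\mathcal F}.
\]
The condition $\norm u_{H^1}\le\eta^2$ holds for large $t$. Gronwall's lemma from $+\infty$ gives
\[
\sqrt{\mathcal F(t)}\le\epsilon\,e^{C/\sqrt v}\int_t^\infty(1+v(s-t))^Ce^{-vs/2}\,ds.
\]
This implies the stated bound, which improves the condition. A continuity argument finishes the proof.
\end{proof}

\begin{corollary}\label{exact}
There is an odd global solution $\phi^+$ such that, for all $j\ge0$ and $t\ge-1/v$,
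\[
\norm{(\phi^+-\tilde\phi,\ \phi_t^+-\tilde\phi_t)}_{H^{j+1}\times H^j}\le C_je^{-4/v}e^{-vt/4}.
\]
\end{corollary}
\begin{proof}
Let $\psi_N$ equal $\tilde\phi$ for $t\ge N$, and solve the equation for $t\le N$ with matching Cauchy data. Lemma \ref{stab} and \eqref{tilde} give the bound for $j=0$, uniformly in $N$, with $e^{-9/(2v)}$ in place of $e^{-4/v}$. For $u=\psi_N-\tilde\phi$, Duhamel's formula for $\partial_t^2-\partial_x^2+1$ gives
\[
\norm{\vec u(t)}_{H^{j+1}\times H^j}\le C_j\int_t^\infty\big(\norm u_{H^j}+\norm{\Lambda(\tilde\phi)}_{H^j}\big)ds.
\]
So each further derivative costs a factor $C_j/v$. Let $N\to\infty$ along a locally convergent subsequence.
\end{proof}

By the uniqueness result of \cite{CJ}, $\phi^+$ is the solution in Theorem \ref{kinetic}, up to our scaling and a time translation.

\section{Approximate solution with exponentially small error}\label{S4}
\begin{proof}[Proof of Theorem \ref{upper}]
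\textbf{Step 1.} (The turning time.) For complex $|t|\le c/v$, the real half-line lies within $r_0$ of $C_t$, and $|\phi-\Psi|\lesssim v^{7/4}e^{-h}$ there. We use \eqref{decomp}, the bounds in Step 1 of the proof of Proposition \ref{complex}, the bound on $u_x$ in Lemma \ref{linear}, and Cauchy's estimate on this disc. For real $|t|\le1$ they give
\begin{equation}\label{turn}
\phi_t(t)=-v^2t\,H'(x-a)+O(v^{11/4})\quad\text{in }L^2(0,\infty).
\end{equation}
By Lemma \ref{spec} and the intermediate value theorem, there is a real $t_0=O(v^{3/4})$ with $\Pi_0\phi_t(t_0)=0$. Apply Lemma \ref{gap} with $n=0$ and $\tau_1=\tau_0$. Since
\[
\int_{\tau_0}^S(\omega_1(\mathsf a)-\delta)\,d\tau\ge S+\frac{cS}{\ln^2S}-CS^{7/8},
\]
we get $\norm{w(\tau)}\lesssim\epsilon_v:=\exp(-S-cS/\ln^2S)$ for $|\tau-S|\le1$, with a smaller $c$. Elliptic regularity for \eqref{weq} and Corollary \ref{exact} yield
\begin{equation}\label{small}
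\norm{\phi_t^+(t_0)}_{H^j}\le C_j\epsilon_v\quad\text{for all }j.
\end{equation}

\textbf{Step 2.} (Gluing.) Let $\phi_\pm(t)=\phi^+(t_0\pm t)$ and $d=\phi_+-\phi_-$. The function $d$ solves a linear wave equation whose potential has uniformly bounded derivatives on $|t|\le1$, with data $(0,2\phi_t^+(t_0))$. Hence $\norm{\partial_t^ld}_{H^j}\le C_{j,l}\epsilon_v$ there.

Let $\varphi=\phi_-+\chi(t)d$, where $\chi$ is smooth, equals $0$ for $t\le-1$ and equals $1$ for $t\ge1$. Then
\[
\Lambda(\varphi)=\chi''d+2\chi'd_t+\big[W'(\phi_-+\chi d)-W'(\phi_-)\big]-\chi\big[W'(\phi_-+d)-W'(\phi_-)\big].
\]
This vanishes for $|t|\ge1$, and satisfies the same bounds as $d$ for $|t|\le1$.

As $t\to\pm\infty$, the right kink of $\varphi$ is centered at $v|t|+vt_0+a_0$. In the original variables, set $\phi_v(t,x)=\varphi(\sqrt2t-t_0-a_0/v,\sqrt2x)$. This function has all the stated properties, with $\mathsf e_v=\sqrt2(a_0+vt_0)$.
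\end{proof}

\section{Optimality of the error}\label{S5}
The lower bounds will follow from this statement.

\begin{theorem}\label{core}
There is $C$ such that $\norm{\phi_t(t_0)}\ge\exp(-S-CS/\ln^2S)$ for all small $v$ and all real $|t_0|\le v^{2/3}$.
\end{theorem}

Suppose that it is false. Then there are $v_j\to0$ and $|t_j|\le v_j^{2/3}$ for which the corresponding solutions satisfy
\begin{equation}\label{contra}
\norm{\phi_t(t_j)}\le\exp(-S_j-jS_j/\ln^2S_j).
\end{equation}

\subsection{The limit near the singularity}
By Proposition \ref{complex} and Montel's theorem, a subsequence of the functions $\phi(iS_j-i\tau,x)$ converges to a holomorphic solution of
\[
\Phi_{\tau\tau}+\Phi_{xx}=W'(\Phi),\qquad\re\tau+\im\tau>R+3.
\]
It is defined for $x$ near the contour $C_\tau$ associated with $a=\ln(\sqrt8\tau)$. The estimates of Section \ref{S2} pass to the limit, with $v=0$ and $\kappa=\rho\simeq|\tau|^{-1}$.

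Let $\Sigma=\tau_0+\{0\le\arg\le2\pi/3\}$. In $\Sigma$, equation \eqref{beq} becomes $b''-2\tau^{-2}b=\frac12\tau^{-4}\ln\tau+O(|\tau|^{-4})$. The homogeneous solutions $\tau^2$ and $\tau^{-1}$ are excluded by $b=O(|\tau|^{-7/4})$. Variation of constants from infinity gives
\begin{equation}\label{blog}
b=\frac{\ln\tau}{8\tau^2}+O(|\tau|^{-2})\quad\text{in }\Sigma.
\end{equation}
From now on $w=\im\Phi$, for real $\tau\ge\tau_0$ and $x\ge0$. It is the limit of the functions $w$ of Section \ref{S3}, and satisfies \eqref{weq} and \eqref{Vest} with $\mathsf a=\ln(\sqrt8\tau)$.

\begin{lemma}\label{nomodes}
We have $\norm{w(\tau)}\le\exp(-2\tau+C\tau^{7/8})$.
\end{lemma}
\begin{proof}
For large $n$, define $\tau_n$ by $\omega_n(\mathsf a(\tau_n))+3\delta(\tau_n)=2$. By Lemma \ref{spec}, this sequence increases to infinity, and $O(\ln^{10}\tau)$ of its terms lie below $\tau$.

Fix $n$. For large $j$, Lemma \ref{gap} applies on $[\tau_n,S_j]$, and $\int_{\tau_n}^{S_j}\omega\le S_j+C_nS_j/\ln^2S_j$. By \eqref{contra}, the last term in that lemma tends to zero as $j\to\infty$. In the limit, $\omega\ge2-4\delta$ on $[\tau_n,\tau_{n+1}]$. So, for $\tau$ in this interval,
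\[
\sup_{[\tau,\infty)}\norm w\le\exp\Big(4\sqrt{\tau_n}-\int_{\tau_n}^\tau(2-4\delta)\Big)\sup_{[\tau_n,\infty)}\norm w.
\]
Iterating in $n$ proves the lemma.
\end{proof}

\subsection{A monotonicity formula}
The next proposition is the main point of the proof. It relies on the fact that new eigenvalues of $L_a$ keep emerging from the threshold $4$ as $a$ grows. The functional we use is related to the parabolic frequency of Poon \cite{Po}.

\begin{proposition}\label{flat}
We have $\sup_x(|w|+|w_x|)\lesssim\exp(-2\tau-c\tau^{3/4})$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} (Parabolic coordinates.) Let $\tau=T-q^2/2$ and $x=q\sqrt{2T}$, so that
\[
(2T+q^2)(\partial_\tau^2+\partial_x^2)=2T\partial_T^2+\partial_T+\partial_q^2.
\]
In this proof $T$ is large and $a=\ln(\sqrt8T)$. Norms and scalar products are those of $L^2((0,\infty),dq)$, and a prime on a function of $(T,q)$ means $\partial_T$.

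Let $\chi$ be a smooth cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\tilde w=(1-\chi(\tau-\tau_0))w,\qquad\mathcal V=(2T+q^2)(V-4)\chi(x/T^{9/10}),\qquad\mathcal L=-\partial_q^2+4q^2+\mathcal V,
\]
with the Dirichlet condition at $q=0$. For $\tau\ge0$ we have $2T-2\tau=x^2/(2T)\le x$. So Lemma \ref{nomodes}, elliptic estimates and \eqref{Vest} give
\[
|(V-4)\tilde w|\le\exp(-2T-x/4+CT^{7/8}).
\]
Where $\tau\le\tau_0+2$, we have $x=2T+O(1)$, and $w$ and its derivatives are $O(e^{-5T/2})$. Hence
\begin{equation}\label{par}
\norm{2T\tilde w''+\tilde w'-8T\tilde w-\mathcal L\tilde w}\le\exp(-2T-T^{8/9}).
\end{equation}
In particular $n=\norm{\tilde w}$ satisfies $2Tn''+n'-8Tn\ge-\exp(-2T+CT^{7/8})$ in the sense of distributions, and it grows at most polynomially. The maximum principle gives
\begin{equation}\label{apriori}
\norm{\tilde w(T)}\le\exp(-2T+C'T^{7/8}).
\end{equation}
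We also note that, by elliptic estimates,
\begin{equation}\label{ell}
\sup_q|\partial^j\tilde w(T)|\le C_jT^{C_j}\Big(\sup_{|T'-T|\le1}\norm{\tilde w(T')}+e^{-5T/2}\Big).
\end{equation}

For $\lambda\ge0$, let $\nu=(2+\lambda)/8$ and $T_\lambda=\max(T_0,\lambda^{4/3})$, where $T_0$ is a large constant. The function
\[
\varphi_\lambda(T)=c_\lambda e^{-2T}\int_0^\infty e^{-4Ts}s^{\nu-1}(1+s)^{-\nu-1/2}\,ds
\]
solves $2T\varphi''+\varphi'=(8T+\lambda)\varphi$. We normalize it by $\varphi_\lambda(T_\lambda)=e^{-2T_\lambda}$. Let $\mathbb E$ be the mean for the probability density proportional to the integrand. Then $\beta:=-\varphi_\lambda'/\varphi_\lambda=2+4\mathbb Es$, and integration by parts gives $\nu=4T\,\mathbb Es+(\nu+\frac12)\mathbb E\frac s{1+s}$. Thus
\begin{equation}\label{beta}
\frac\nu{T+\nu}\le\beta-2\le\frac\nu T.
\end{equation}
Set $u=u_\lambda=\tilde w/\varphi_\lambda$, $M=(\mathcal L-\lambda)/(2T)$ and $\tilde\beta=2\beta-1/(2T)$. By \eqref{par} and \eqref{beta}, uniformly in $\lambda\ge0$ and $T\ge T_\lambda$,
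\begin{equation}\label{ueq}
u''=\tilde\beta u'+Mu+g,\qquad\norm g\le T^{-2}.
\end{equation}

\textbf{Step 2.} (The region between the kinks.) Let $y=x-a$, and let $J$ solve $J_{xx}=(V_0(y)-4)J$ with $J(0)=0$ and $J_x(0)=1$. For $y\ge0$,
\[
J=Ay+B+O(e^{-y}),\qquad J_x=A+O(e^{-y}).
\]
Expand $J$ in the two solutions which behave like $\cos\sqrt3y$ and $\sin\sqrt3y$ at $-\infty$. They are independent, so they are not both bounded at $+\infty$. This shows that
\begin{equation}\label{A}
A=A_0\sin(\sqrt3a+\vartheta_0)+O(T^{-2}),\qquad B=O(1),
\end{equation}
with constants $A_0\ne0$ and $\vartheta_0$.

Put $\mathcal I=J_x^2-(V_0-4)J^2$. Then $\mathcal I_x=-V_0'J^2$ and $(x\mathcal I-JJ_x)_x=-(2(V_0-4)+xV_0')J^2$. Integration gives
\begin{equation}\label{virial}
\int_0^\infty\big(2(V_0-4)+(x-2)V_0'\big)J^2\,dx=-2+AB-(a-2)A^2\le-2+\frac Ca.
\end{equation}

Next let $|\lambda|\le T^{9/10}$, let $f(q)$ vanish at $0$, and write $f=pJ+r$ with $p=f_x(0)$. We claim that
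\begin{equation}\label{volterra}
\norm{e^{-x/a}r}_{L^2(0\le x\le2T^{9/10},\,dx)}+\sup_{x\le10a}(|r|+|r_x|)\le a^C\Big(T^{1/4}\norm{Mf}+\frac{1+|\lambda|}T|p|\Big).
\end{equation}
Indeed, for $x\le2T^{9/10}$ we have $M=-\partial_x^2+V_0(y)-4+\epsilon(x)$, where $|\epsilon|\lesssim x^2/T^2+(1+|\lambda|)/T\lesssim T^{-1/10}$. So $r$ has zero Cauchy data and solves
\[
-r_{xx}+(V_0-4)r=Mf-\epsilon pJ-\epsilon r.
\]
The Volterra kernel of this equation and its derivative in $x$ are $O(1+|x-x'|)$. Its norm in the weighted space is therefore $O(a^2)$, and the last term is absorbed. Since $dx=\sqrt{2T}\,dq$, this proves \eqref{volterra}.

\textbf{Step 3.} (Monotonicity.) Write $X=\norm{Mu}$, $Y=\norm{u'}$ and $p=u_x|_{x=0}$. Define
\[
E_\lambda=2T\langle Mu,u\rangle-2TY^2-T\langle Mu,u'\rangle+\frac1T,\qquad\mathcal D=\frac T2(X^2+Y^2)+\frac{p^2}{\sqrt T}.
\]
We claim that, if $T_0$ is large,
\begin{equation}\label{mono}
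E_\lambda'\le-\mathcal D\qquad\text{for all }\lambda\ge0,\ T\ge T_\lambda.
\end{equation}
By \eqref{ueq},
\begin{align*}
E_\lambda'={}&-8T\beta Y^2-T\langle Mu',u'\rangle-TX^2-T\tilde\beta\langle Mu,u'\rangle\\
&+\langle\mathcal V'u,u\rangle-\tfrac12\langle\mathcal V'u,u'\rangle-T\langle g,4u'+Mu\rangle-T^{-2}.
\end{align*}
Uniformly as $T\to\infty$, we have $M\ge-\frac{27}5-o(1)$, $\beta\ge2$ and $\tilde\beta=4+o(1)$. Since $4XY\le\frac25X^2+10Y^2$, the first line is at most $-(\frac35-o(1))T(X^2+Y^2)$.

By \eqref{Vest},
\[
\mathcal V'=2(V_0(y)-4)+(x-2)V_0'(y)+O(a^CT^{-1/2}e^{-y_+}).
\]
Hence \eqref{virial} and \eqref{volterra} give
\[
\langle\mathcal V'u,u\rangle\le-\frac{19}{10}\frac{p^2}{\sqrt{2T}}+a^CX^2,\qquad|\langle\mathcal V'u,u'\rangle|\le a^C(T^{-1/4}|p|+X)Y.
\]
Young's inequality now proves \eqref{mono}.

\textbf{Step 4.} (Good times and resonant times.) Put $q_1=10a/\sqrt{2T}$. On $(q_1,\infty)$ we have $\mathcal V=O(T^{-10})$.

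Call $T$ \emph{good} if $|\sin(\sqrt3a+\vartheta_0)|\ge\frac1{10}$. The good times form a periodic set in $\ln T$, of density greater than $\frac9{10}$. Let $\mathcal O=\{6,14,22,\dots\}$ be the Dirichlet spectrum of $-\partial_q^2+4q^2$. For each fixed $\lambda_1$ and all large good $T$,
\begin{equation}\label{good}
\operatorname{spec}\mathcal L\cap[-T^{9/10},\lambda_1]\subset\mathcal O+O(aT^{-1/2}).
\end{equation}
To see this, take an eigenfunction $f$ with eigenvalue in this range and $f_x(0)=1$. By \eqref{volterra}, $f=9aA+O(1)$ and $f_x=A+o(1)$ at $q_1$. So $0<f(q_1)/f_q(q_1)\lesssim aT^{-1/2}$. The eigenvalue is thus within $O(T^{-10})$ of an eigenvalue $\mu$ of $-\partial_q^2+4q^2$ on $(q_1,\infty)$ with this Robin condition. The sign of the condition gives $\mu\ge0$. The normalized decaying solution of $-f_{qq}+4q^2f=\mu f$ then has the value $O(aT^{-1/2})$ at $q=0$. As a function of $\mu$, this value vanishes exactly on $\mathcal O$, and its zeros are simple. This proves \eqref{good}.

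Call $T$ \emph{resonant} if $|A|\le T^{-1/4}$. By \eqref{A}, there are arbitrarily large $T_1$ such that every time in $[T_1,T_1+cT_1^{3/4}]$ is resonant. For fixed $\lambda$ and large resonant $T$,
\begin{equation}\label{res}
\norm u^2\lesssim T\mathcal D.
\end{equation}
Indeed, \eqref{volterra} gives $\sup_{q\le q_1}|u|+|u_q(q_1)|\lesssim T^{1/4}|p|+TX$. Moreover,
\[
\norm u_{L^2(q_1,\infty)}\lesssim\norm{(-\partial_q^2+4q^2-\lambda)u}_{L^2(q_1,\infty)}+|u(q_1)|+|u_q(q_1)|.
\]
This follows by solving the differential equation on a bounded interval, and integrating by parts where $4q^2\ge\lambda+1$. The two estimates imply \eqref{res}.

\textbf{Step 5.} (Positivity.) Let $\mathcal S$ be the set of $\lambda\ge0$ such that $E_\lambda\ge0$ on $[T_\lambda,\infty)$. It is closed, by continuity. We show that $\mathcal S=[0,\infty)$. In this step constants may depend on $\lambda$.

\emph{(a) $0\in\mathcal S$.} Otherwise $-E_0$ is eventually positive and nondecreasing. At good times, \eqref{good} gives $-\langle\mathcal Lu,u\rangle\le T^{-9/10}\norm{\mathcal Lu}^2$, and so $-E_0\lesssim T^{1/10}\mathcal D$. By \eqref{mono}, $-E_0\ge\exp(cT^{9/10})$ for large $T$. This contradicts \eqref{apriori} and \eqref{ell}.

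\emph{(b) If $\lambda\in\mathcal S$, then $\norm{u_\lambda}\lesssim T^{-\epsilon}$ for some $\epsilon>0$.} We have $\int_T^\infty\mathcal D\le E_\lambda(T)$, so $\norm u^2\lesssim\ln T$. Let $d$ be $\frac78$ of the distance from $\lambda$ to the first point of $\mathcal O$ strictly above $\lambda$. At large good times, \eqref{good} gives
\[
\langle(\mathcal L-\lambda)u,u\rangle\le d^{-1}\norm{(\mathcal L-\lambda)u}^2+CaT^{-1/2}\norm u^2.
\]
Since $\norm{(\mathcal L-\lambda)u}^2\le8T\mathcal D$, we obtain, for all large $T$,
\[
E_\lambda'\le-\frac d{9T}\,\mathbf 1_{\rm good}\,(E_\lambda-T^{-2/5}).
\]
By Gronwall's lemma, $E_\lambda\lesssim T^{-2\epsilon}$ with $2\epsilon=\min(\frac d{10},\frac13)$. As $\int_T^{2T}Y\lesssim E_\lambda(T)^{1/2}$, the function $u$ converges in $L^2$ to a limit $u_\infty$, at the rate $T^{-\epsilon}$. It remains to prove that $u_\infty=0$.

If $\lambda\notin\mathcal O$, then \eqref{good} gives $\norm u^2\lesssim T\mathcal D$ at good times. Since $\mathcal D$ is integrable, $u_\infty=0$.

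If $\lambda\in\mathcal O$, then $d=7$ and $E_\lambda\lesssim T^{-1/3}$. If $u_\infty$ were nonzero, integrating \eqref{res} over the resonant intervals would give $E_\lambda(T_1)\gtrsim T_1^{-1/4}$ for arbitrarily large $T_1$. This is impossible.

\emph{(c) If $\norm{u_\lambda}\to0$, then $\lambda\in\mathcal S$.} Otherwise $E_\lambda\le-c$ for large $T$. By \eqref{ell}, $E_\lambda$ is polynomially bounded. By \eqref{ueq} and \eqref{mono}, the function $n=\norm u^2$ satisfies
\[
T(n''-\tilde\beta n')\le E_\lambda-CE_\lambda'+o(1).
\]
Integrate against $\chi_0(T/T_2)$, where $e^s\chi_0(s)$ is smooth and nondecreasing, equals $0$ for $s\le1$ and equals $1$ for $s\ge2$. Integrate by parts, and let $T_2\to\infty$. Since $\chi_0'\ge-\chi_0$, the right side is at most $-cT_2$. The left side is $o(T_2)$, because $n\to0$ and $\beta'=\beta^2-4-\frac{\beta+\lambda}{2T}=O(1/T)$. This is a contradiction.

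By \eqref{beta}, $\varphi_\lambda\simeq e^{-2T}T^{-(2+\lambda)/8}$. So (b) and (c) show that $\mathcal S$ is open in $[0,\infty)$. With (a), this gives $\mathcal S=[0,\infty)$.

\textbf{Step 6.} (Conclusion.) By (b) with $\lambda=0$, $\norm{\tilde w}\lesssim e^{-2T}$. Take a large $T_1$ and $\lambda=T_1^{3/4}$, so that $T_\lambda=T_1$. By \eqref{ell}, $\norm{u_\lambda(T_1)}+E_\lambda(T_1)\le T_1^C$ with a constant independent of $T_1$. Positivity of $E_\lambda$ and \eqref{mono} then give $\norm{u_\lambda(2T_1)}\lesssim T_1^C$. By \eqref{beta}, $\varphi_\lambda(2T_1)\le e^{-4T_1-c\lambda}$. Hence $\norm{\tilde w(T)}\lesssim\exp(-2T-cT^{3/4})$. The proposition follows from \eqref{ell}, since $T\ge\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}
We show that Proposition \ref{flat} is incompatible with \eqref{blog}. Let $Q(\Phi)=W'(\Phi)-4(\Phi-1)$, which vanishes to second order at $\Phi=1$. For $\re K<\frac52$, put
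\[
F(\tau,K)=\Phi_x(\tau,0)+K+\int_{C_\tau}e^{Kx}Q(\Phi)\,dx.
\]
This function is holomorphic, and polynomially bounded in $\tau\in\Sigma$. For real $\tau$ and $K$, its imaginary part is
\[
F_1(\tau,K)=w_x(\tau,0)+\int_0^\infty e^{Kx}(V-4)w\,dx.
\]
Let $\Gamma=\tau_0+e^{2\pi i/3}[0,\infty)$. For $|\alpha|<\frac\pi2$, set $\omega=2\cos\alpha$, $K=2\sin\alpha$ and
\[
\mathcal A=\mathcal A_1-\mathcal A_2,\qquad\mathcal A_1(\alpha)=\im\int_\Gamma e^{\omega\tau}F(\tau,K)\,d\tau,\qquad\mathcal A_2(\alpha)=\int_{\tau_0}^\infty e^{\omega\tau}F_1(\tau,K)\,d\tau.
\]
The function $\mathcal A_1$ is real analytic. By Proposition \ref{flat} and \eqref{Vest},
\[
|(V-4)w|\lesssim e^{-2\vartheta\tau}e^{-\frac54(2-\vartheta)y_+}\qquad\text{for }0\le\vartheta\le1.
\]
On the circle $\omega^2+K^2=4$ we have $K+\frac58\omega<\frac{12}5<\frac52$. Taking $\vartheta$ slightly above $\omega/2$, we see that $\mathcal A_2$ is real analytic for $\alpha\ne0$, and bounded as $\alpha\to\frac\pi2$. Taking $\vartheta=\frac15$, we see that $F_1(\tau,2)$ decays exponentially.

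\textbf{Step 1.} ($\mathcal A$ vanishes for $\alpha<0$.) For $K<0$, let $G(\tau)=\int_{C_\tau}e^{Kx}(\Phi-1)\,dx$. Two integrations by parts give $G''-\omega^2G=F$, that is,
\[
e^{\omega\tau}F=\big(e^{\omega\tau}(G'-\omega G)\big)'.
\]
As $0<\omega<2$, there are no boundary terms at infinity. Both $\mathcal A_1$ and $\mathcal A_2$ equal $-e^{\omega\tau_0}\im(G'-\omega G)(\tau_0)$.

\textbf{Step 2.} ($\mathcal A$ vanishes for $\alpha>0$.) For complex $|K|\le1$, Proposition \ref{flat} gives $|F_1|\lesssim\exp(-2\tau-c\tau^{3/4})$. For small $\alpha$ with $|\arg(\pm\alpha)|\le\pi/5$ we have $\re\omega\le2$. So $\mathcal A$ extends holomorphically to these two sectors near $0$.

Let $\mathcal A^N$ be obtained by stopping the integral $\mathcal A_2$ at $\tau=N$. It differs from $\mathcal A$ by $O(e^{-cN^{3/4}})$ in both sectors. Since $|\omega-2|\lesssim|\alpha|^2$, it is holomorphic and bounded, uniformly in $N$, on a disc $|\alpha|\le c'N^{-1/8}$. By Step 1, it is $O(e^{-cN^{3/4}})$ on the negative radius. The two-constants theorem gives the same bound, with a smaller $c$, on the disc of half the radius.

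Choosing $N\simeq|\alpha|^{-8}$, we obtain $|\mathcal A(\alpha)|\lesssim\exp(-c|\alpha|^{-6})$ for small $\alpha$ with $|\arg\alpha|\le\pi/5$. The opening of this sector exceeds $\pi/6$, so $\mathcal A$ vanishes there by the Phragm\'en--Lindel\"of principle. By analyticity, $\mathcal A=0$ on $(0,\frac\pi2)$.

\textbf{Step 3.} ($\mathcal A$ is singular at $\alpha=\frac\pi2$.) By \eqref{an1}, \eqref{an2} and \eqref{decomp},
\[
\Phi=H(y)+bH'(y)+O\big(|\tau|^{-2}e^{-h}\max(1,e^{-\re y})\big).
\]
Let $I(K)=\int_\R e^{Ky}Q(H)\,dy$. Then $\int_\R e^{Ky}Q'(H)H'=-KI(K)$, and
\[
I(2)=\big[e^{2y}(H'-2(H-1))\big]_{-\infty}^{\infty}=2.
\]
With \eqref{blog}, we obtain, for $\tau\in\Sigma$ and complex $|K-2|\le\frac14$,
\[
F=8^{K/2}I(K)\Big(\tau^K-\frac K8\tau^{K-2}\ln\tau\Big)+r(\tau,K),\qquad|r|\lesssim1+|\tau|^{\re K-2}.
\]
For real $z>-1$, rotation of the contour gives
\[
\im\int_\Gamma e^{\omega\tau}\tau^z\,d\tau=-\sin(\pi z)\,\omega^{-z-1}\int_0^\infty e^{-s}s^z\,ds.
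\]
Use this formula at $z=K$, and its derivative at $z=K-2$. As $\omega\to0$ we have $K=2-\omega^2/4+O(\omega^4)$. So the explicit terms of $F$ contribute to $\mathcal A_1$ the amount
\[
16\Big(\frac\pi{2\omega}+\frac\pi{4\omega}\Big)(1+o(1))=\frac{12\pi+o(1)}\omega.
\]
By Cauchy's estimate, $|r(\tau,K)-r(\tau,2)|\lesssim\omega^2|\tau|^{1/4}$, and this difference contributes $O(1)$. To treat $r(\tau,2)$, we integrate in $\omega$:
\[
\int_\epsilon^{1/2}\im\int_\Gamma e^{\omega\tau}r(\tau,2)\,d\tau\,d\omega=O(1)-\im\int_\Gamma e^{\epsilon\tau}r(\tau,2)\frac{d\tau}\tau.
\]
Deform $\Gamma$ into $[\tau_0,1/\epsilon]$ followed by the ray $1/\epsilon+e^{2\pi i/3}[0,\infty)$. On the segment, $\im r=F_1(\tau,2)$ decays exponentially. The ray contributes $O(1)$, because $r(\cdot,2)$ is bounded. Therefore
\[
\int_\epsilon^{1/2}\mathcal A\,d\omega=(12\pi+o(1))\ln\frac1\epsilon\qquad\text{as }\epsilon\to0.
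\]
This contradicts Step 2. So \eqref{contra} is impossible, and Theorem \ref{core} is proved. \qed

\subsection{Proof of Theorems \ref{lower} and \ref{kinetic}}
\begin{proof}[Proof of Theorem \ref{kinetic}]
The upper bound is \eqref{small}. For $|t|\le v^{2/3}$, the lower bound follows from Theorem \ref{core} and Corollary \ref{exact}.

Since $\phi^+$ is odd, the momentum $P_+(t)=-\int_0^\infty\phi_t^+\phi_x^+\,dx$ satisfies $\dot P_+=\frac12\phi_x^+(t,0)^2\ge0$, a monotonicity also used in \cite{M2}. By \eqref{turn}, $P_+(\pm v^{2/3})=\pm(\frac14+o(1))v^{8/3}$. The conserved energy bounds $\norm{\phi_x^+}$. Hence $\norm{\phi_t^+(t)}\gtrsim|P_+(t)|\gtrsim v^{8/3}$ for $|t|\ge v^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Suppose that the supremum in the statement is at most $\epsilon$, where $0<\epsilon\le e^{-S}$. Rescale $\psi$ and translate time by $a_0/v$, so that $\psi$ has the same asymptotics as $\tilde\phi$ at $+\infty$. Then $\norm{\Lambda(\psi)(t)}\lesssim v^{-1}\epsilon e^{-v|t|/2}$.

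Define $t_1$ by $vt_1=\sqrt2\,\mathsf e-2a_0$, so that $|t_1|\le\sqrt2/v$. The function $\psi(t_1-t)$ also has the asymptotics of $\tilde\phi$, and satisfies the same error bound. Apply Lemma \ref{stab} to both functions at the time $t_1/2$. Their time derivatives there are opposite, so Corollary \ref{exact} gives
\[
\norm{\phi_t^+(t_1/2)}\le\epsilon\,e^{C/\sqrt v}+Ce^{-4/v}.
\]
The lower bound of Theorem \ref{kinetic} now gives the required lower bound on $\epsilon$.
\end{proof}

\appendix
\section{Complementary information}
\begin{proof}[Proof of Lemma \ref{spec}]
In the variable $y$, $L_a$ is the Dirichlet restriction of $L\ge0$ to $(-a,\infty)$. This gives monotonicity. The Lipschitz bound holds because $V_0'$ is bounded. Since $V_0(x-a)\le1$ on $(0,a/2)$, test functions supported there give $\omega_n^2\le1+4\pi^2(n+1)^2/a^2$.

The eigenfunction $f$ for $\omega_1^2$ vanishes at $0$ and at one interior point. By Rolle's theorem, $g=\mathsf Df=H'(f/H')'$ vanishes at some $x_0>0$. It is a nontrivial decaying solution of $\mathsf D\mathsf D^*g=\omega_1^2g$. By \eqref{darboux} and Poincar\'e's inequality,
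\[
(\omega_1^2-1)\int_{x_0}^\infty g^2=\int_{x_0}^\infty g_x^2+3H(x-a)^4g^2\gtrsim a^{-2}\int_{x_0}^\infty g^2.
\]
This is the lower bound on $\omega_1$. The claims about the ground state follow from it, by using a cutoff of $H'(x-a)$ as a test function.

For $0\le K\le\sqrt3$, let $f_K(y)\sim e^{-Ky}$ be the Jost solution of $Lf=(4-K^2)f$. For a large fixed $y_1$, it is positive on $[y_1,\infty)$. Its Cauchy data at $y_1$ are Lipschitz in $K$ and bounded away from zero. Since $4-K^2\ge1$ and $V_0-1=O(e^{2y})$, the transfer matrices between points of $[-a,y_1]$ are $O(a)$. Hence $|f_K|\lesssim a$ and $|f_K-f_{K'}|\lesssim a^3|K-K'|$ on this interval. If $K\ne K'$ both correspond to eigenvalues, orthogonality gives
\[
0=\int_{-a}^\infty f_Kf_{K'}\ge\int_{-a}^{y_1}f_Kf_{K'}\ge c-Ca^5|K-K'|.
\]
Thus $|K^2-K'^2|\ge|K-K'|^2\gtrsim a^{-10}$, which proves the last claim.
\end{proof}

\end{document}
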